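\documentclass[11pt]{amsart}

\usepackage[a4paper,text={14.5cm,24cm},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\textup{(\arabic*)}}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Dl}{\mathcal{D}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\id}{\textup{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\GL}{GL}
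\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Punctual Cremona maps of space that are not regular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct pseudo-isomorphisms between blowups of $\P^3$ at finitely many distinct points that are not products of linear maps and standard cubic involutions.
This answers a question going back to Kantor.
Adding countably many generators does not change the answer.
\end{abstract}

\maketitle

\tableofcontents

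\section{Introduction}

A birational map of the complex projective plane lifts to an isomorphism between two surfaces obtained by blowing up points. By the Noether--Castelnuovo theorem, it is also a product of linear maps and standard quadratic involutions.
In dimension $3$, each of these two properties singles out a classical family of Cremona maps.

The first family consists of the \emph{punctual} maps. These are the elements of $\Bir(\P^3)$ that lift to a pseudo-isomorphism, that is, an isomorphism in codimension $1$, between two threefolds obtained from $\P^3$ by blowing up points.

The second family is the group $G\subset \Bir(\P^3)$ generated by $\PGL_4(\C)$ and by the standard cubic involution
\[
\sigma\colon (x,y,z)\mapsto \bigl(\tfrac1x,\tfrac1y,\tfrac1z\bigr).
\]
Its elements are called \emph{regular}, after Coble \cite{Coble}.

The involution $\sigma$ is punctual, and so is a product of such involutions whose base points are in general position.
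Some special products are not punctual, see \cite[\S4 and \S8]{BH}.
In the other direction, the analogue of the Noether--Castelnuovo theorem would say that \emph{every punctual map is regular}.
A factorisation theorem of this kind was asserted in 1897 by Kantor \cite{Kantor}, for maps ``without fundamental curves of the first kind'', but his argument has not been accepted as a proof.
The subject was taken up by Coble, Hudson \cite[p.~318]{Hudson} and Du Val \cite{DuVal}.
The above definition of punctual maps, and with it the precise form of the question, is due to Dolgachev and Ortland \cite{DO}. We refer to \cite[\S8]{BH} for a comparison of the definitions found in the literature.
Our main result is that the answer is negative, even when infinitely near points are forbidden:

\begin{theoremA}
\label{t:main}
There exist two finite sets of distinct points $P,Q\subset \P^3_\C$ and a map $g\in\Bir(\P^3_\C)$ such that $g$ induces a pseudo-isomorphism $\Bl_P\P^3\rat \Bl_Q\P^3$, and $g$ is not a product of linear maps and of copies of $\sigma$.
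\end{theoremA}

Several obstructions to regularity were known.
A regular map only contracts rational surfaces, which is the idea behind the theorem of Hudson and Pan on generators of $\Bir(\P^3)$ \cite{Hudson,Pan}.
Blanc and Hed\'en \cite{BH} proved that these surfaces also have even discrepancy.
Punctual maps share both properties.
One could also use the homomorphisms from $\Bir(\P^3)$ constructed in \cite{BLZ}, but our examples lie in the normal closure of $G$, so no homomorphism that is trivial on $G$ detects them.
The sets $P$ and $Q$ that we obtain are large, and are built from special incidences. We make no claim about very general sets of points, for which we refer to Gachet \cite{Gachet}, who proved that the blowup of $8$ very general points has no nontrivial pseudo-automorphism.

The proof combines a new obstruction with a construction, and is divided as follows.

Section~\ref{s:generalities} sets up a notation for following divisors through a birational map, and lists the regular maps that we use.

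Section~\ref{s:walls} gives the obstruction.
To a $\P^1$-fibration and a curve $e$ in its base $S$ such that $4K_S+e$ is effective, we attach linear forms on linear systems, whose signs are not changed by regular maps. We call these data \emph{walls}.
The estimate behind this is an adaptation of Sarkisov's proof of the rigidity of conic bundles \cite{Sarkisov}, see also \cite{Corti}. Keeping track of elementary transformations along complicated curves is also the principle of \cite{BLZ}.
A given Cremona map only crosses walls over countably many curves $e$, and this leads to the following stronger form of Theorem~\ref{t:main}:

\begin{theoremA}
\label{t:main_bis}
For every countable subset $\Sigma\subset\Bir(\P^3_\C)$, the map $g$ in Theorem~\textup{\ref{t:main}} can be chosen outside the group generated by $\PGL_4(\C)$, $\sigma$ and $\Sigma$.
\end{theoremA}

Section~\ref{s:clusters} shows that punctual regular maps can have arbitrary jets at finitely many points. We deduce that regular maps can turn ordinary blowups of distinct points into weighted blowups.

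Section~\ref{s:crossing} uses these weighted blowups to cross a wall. The outcome is a map $a$ that only extracts ordinary blowups of points, and that contracts surfaces only to points.

Section~\ref{s:proof} concludes by taking $a^{-1}ba$, where $b$ is a punctual regular map that agrees with the identity to high order at these last points.

\section{Generalities}
\label{s:generalities}

The ground field is $\C$.
We view both $\P^3$ and
\[
Y=\P^1\times\P^1\times\P^1
\]
as compactifications of $\A^3$, with function field $\K=\C(x,y,z)$, and we write $\Bir=\Bir(\P^3)=\Bir(Y)$.
Most computations will take place on $Y$.
For $f\in \Bir$, we denote by $U_f\subset Y$ the open set where $f\colon Y\rat Y$ is a local isomorphism.

\subsection{Divisors and constellations}

By a \emph{divisor of $\K$} we mean a divisorial valuation with value group $\Z$.
The group $\Bir$ acts on these by $f(v)=v\circ f^*$.
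For a smooth projective model $Z$ of $\K$, we denote by $\Div(Z)$ the set of irreducible surfaces of $Z$, seen as divisors of $\K$.
We identify a closed point $p\in Z$ with the divisor $\ord_p$, so that $\Div(\Bl_PZ)=\Div(Z)\cup P$ for every finite set of points $P\subset Z$.
A birational map $f\colon Z\rat Z'$ is a pseudo-isomorphism if and only if $f(\Div(Z))=\Div(Z')$.

If $\K=\C(t_1,t_2,t_3)$, a triple of coprime integers defines a monomial divisor, which takes these values on $t_1,t_2,t_3$.
When no coordinates are specified we use $x,y,z$, and denote the divisor by the triple itself.
A divisor with values $1,j,k$ on $t_1,t_2,t_3$ is monomial if and only if the residues of $t_2/t_1^j$ and $t_3/t_1^k$ are algebraically independent.
If $\K=L(\zeta)$ and $e$ is a divisorial valuation of $L$, we denote by $e[\zeta]$ its Gauss extension, given by $\sum c_i\zeta^i\mapsto\min e(c_i)$.

\begin{definition}
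A \emph{constellation} on a smooth model $Z$ is a finite set of divisors of $\K$ whose centres on $Z$ are closed points. These points form its \emph{support}.
A \emph{cluster} is a constellation whose support is one point, and the \emph{clusters of} a constellation are obtained by grouping its elements according to their centre.
Two clusters, possibly on different models, are \emph{isomorphic} if one is sent onto the other by a birational map that is a local isomorphism at its support.

Given $f\in\Bir$ and two constellations $\alpha,\beta$ on $Y$, we write $f\colon\alpha\to\beta$ if
\[
f(\Div(Y)\cup\alpha)=\Div(Y)\cup\beta.
\]
\end{definition}

These arrows can be composed and inverted.
The letters $P,Q$, with or without decorations, always denote finite sets of closed points. So $f\colon P\to Q$ means that $f$ induces a pseudo-isomorphism $\Bl_PY\rat\Bl_QY$.
We shall constantly use the following rule: if $\gamma$ is a constellation with support in $U_f$, then
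\begin{equation}
\label{e:enlarge}
f\colon\alpha\to\beta\quad\text{implies}\quad f\colon\alpha\cup\gamma\to\beta\cup f(\gamma).
\end{equation}

\begin{lemma}
\label{l:determinacy}
Let $v$ be a divisor centred at a point $p\in Y$. There exists $N$ such that $f(v)=v$ for every $f\in\Bir$ that is a local isomorphism at $p$ and has the same $N$-jet as the identity.
\end{lemma}

\begin{proof}
Let $t_1,t_2,t_3$ be affine coordinates centred at $p$.
The rational vector fields $\partial/\partial t_i$ have poles of finite order along $v$, so there exists $N\ge1$ such that $v(\partial F/\partial t_i)\ge v(F)-N$ for all $F\in\K$ and all $i$.
If $f^*t_i-t_i\in\mathfrak m_p^{N+1}$ for each $i$, Taylor's formula gives $v(f^*F-F)>v(F)$ for every nonzero $F\in\Ol_{Y,p}$.
\end{proof}

\subsection{Some regular maps}

Let $o=(\infty,\infty,\infty)\in Y$, and let $o_1,o_2,o_3\in\P^3$ be the points at infinity of the three coordinate axes.
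The divisor $o$ is the plane at infinity of $\P^3$, and the divisors $o_i$ are the three components of $Y\setminus\A^3$. Hence
\begin{equation}
\label{e:YP}
\Div(Y)\cup\{o\}=\Div(\P^3)\cup\{o_1,o_2,o_3\}.
\end{equation}
For $\phi\in\C(x)^*$ we set $\tau_\phi=(x,\phi y,\phi z)\in\Bir$.

\begin{lemma}
\label{l:regular_maps}
\begin{enumerate}
\item The group $G$ contains $\Aut(Y)$, and the maps $\tau_\phi$ and $(x,y+\phi,z)$ for all $\phi\in\C(x)^*$.
\item \label{l:regular_maps:2}
Assume that all zeros and poles of $\phi$ on $\P^1$ are simple. Then $\tau_\phi$ is an isomorphism over the other values of $x$, and $\tau_\phi\colon P\to Q$, where each zero $c$ contributes $(c,\infty,\infty)$ to $P$ and $(c,0,0)$ to $Q$, and each pole $c$ contributes $(c,0,0)$ to $P$ and $(c,\infty,\infty)$ to $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Aut(Y)$ is generated by affine maps and by $\sigma\circ(x+1,y,z)\circ\sigma=(\frac{x}{1+x},y,z)$, so it is contained in $G$.
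Composing $(\frac1x,y,z)\in\Aut(Y)$ with $(\frac1x,\frac yx,\frac zx)\in\PGL_4(\C)$, we get $\tau_{1/x}\in G$.
By conjugating by translations and taking products we get all $\tau_\phi$, and $\tau_\phi$ conjugates $(x,y+1,z)$ to $(x,y+\phi,z)$.

If $c$ is a simple zero of $\phi$ and $t$ is a coordinate on $\P^1$ vanishing at $c$, then $\tau_\phi$ acts on monomial divisors in $t,y,z$ by $(1,-1,-1)\mapsto(1,0,0)\mapsto(1,1,1)$.
At a pole the arrows are reversed. This gives \ref{l:regular_maps:2}.
\end{proof}

\begin{lemma}
\label{l:Y_to_P3}
If $g\colon P\to Q$, there exist $h,h'\in\Aut(Y)$ such that $h'gh^{-1}$ induces a pseudo-isomorphism between two blowups of $\P^3$ at finitely many distinct points.
\end{lemma}

\begin{proof}
Let $(p,q)\in Y^2$ be a general pair. By \eqref{e:enlarge} we have $g\colon P'\to Q'$, where $P'=P\cup\{p,g^{-1}(q)\}$ and $Q'=Q\cup\{g(p),q\}$.
No other point of $P'$ has a coordinate in common with $p$.
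So if $h(p)=o$, then $h(P')\setminus\{o\}\subset\A^3$, and by \eqref{e:YP} the set $\Div(Y)\cup h(P')$ is the union of $\Div(\P^3)$ and of a finite set of points of $\P^3$.
The same holds on the other side if $h'(q)=o$.
\end{proof}

\section{An obstruction to regularity}
\label{s:walls}

\subsection{Walls}

\begin{definition}
A \emph{thick curve} is a pair $(L,e)$, where $L$ is the function field of a rational surface and $e$ is a divisorial valuation of $L$, with the following property: on some smooth projective model $S$ of $L$, the valuation $e$ corresponds to a smooth curve and $\lvert4K_S+e\rvert\ne\emptyset$.
\end{definition}

When we blow up a point of $S$, the class $4K_S+e$ is replaced by its pullback plus $3$ or $4$ times the exceptional curve.
So the property persists, and the mobile part of $\lvert4K_S+e\rvert$ does not change.

\begin{example}
\label{e:thick}
Let $e\subset\P^2$ be a nodal rational curve of degree $13$.
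On the blowup $S$ of the nodes, $4K_S+e$ is the pullback of a line plus twice the sum of the exceptional curves.
So $e$ is thick, and the mobile part of $\lvert4K_S+e\rvert$ is the net of lines.
It follows that two such pairs $(\C(\P^2),e)$ are isomorphic over $\C$ only if the curves are projectively equivalent.
These curves form a family of dimension $38$, so they give uncountably many isomorphism classes of thick curves.
\end{example}

In this section a \emph{linear system} is a finite dimensional subspace $\Lambda\subset\K$, taken up to multiplication by $\K^*$, that defines a birational map onto its image.
The product $\Lambda\Lambda'$ of two linear systems is the span of the products of their elements.
For $f\in\Bir$ we set $\Lambda_f=f^*\langle1,x,y,z\rangle$.

\begin{definition}
A \emph{wall} is a triple $W=(L,e,\zeta)$, where $\C\subset L\subset\K$, the pair $(L,e)$ is a thick curve, and $\K=L(\zeta)$.
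Let $\Ol_e\subset L$ be the valuation ring of $e$, with uniformiser $t$.
We can normalise a linear system $\Lambda$ so that it consists of elements of $\Ol_e[\zeta]$ without a common factor.
Let $\delta$ be their maximal degree in $\zeta$, and let $m$ be the largest integer such that $\Lambda\subset(t,\zeta)^m$. We set
\[
\ell_W(\Lambda)=2m-\delta.
\]
\end{definition}

On the model $S\times\P^1$, the integer $\delta\ge1$ is the degree of $\Lambda$ on the fibres over $S$, and $m$ is its multiplicity along $e\times\{0\}$.
We have $\ell_W(\Lambda\Lambda')=\ell_W(\Lambda)+\ell_W(\Lambda')$.
Any $h\in\Bir$ transports $W$ to a wall $h^*W$, with an isomorphic thick curve, and
\begin{equation}
\label{e:transport}
\ell_{h^*W}(\Lambda_{fh})=\ell_W(\Lambda_f).
\end{equation}

\begin{proposition}
\label{p:adjoint}
Let $W=(L,e,\zeta)$ be a wall and $\Lambda$ a linear system with $\ell_W(\Lambda)=0$, so that $\delta=2m$.
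Let $Z$ be a smooth projective model on which $\Lambda$ is base point free, of class $H$.
Then the ratios of sections of the multiples of $K_Z+\frac1mH$ generate a subfield of $L$ of transcendence degree $2$.
\end{proposition}

\begin{proof}
Let $S$ be a model of $L$ as in the definition of a thick curve.
By Abhyankar's inequality, the restriction to $L$ of a divisor of $\K$ is trivial or divisorial.
All but finitely many surfaces of $Z$ are surfaces of $S\times\P^1$, so after blowing up $S$ we may assume that every surface of $Z$ dominates $S$ or a curve of $S$.

We first construct a model $\pi\colon V\to S$ of $\K$ that is a $\P^1$-bundle, agrees with $S\times\P^1$ over the generic point of $e$, and on which $\Lambda$ has multiplicity at most $m$ along every curve not contained in a fibre.
Let $e'\subset S$ be a curve with local equation $t$. We view the elements of $\Lambda$ as binary forms $F(u,w)$ of degree $2m$ over $\Ol_{e'}$, not all divisible by $t$.
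If $\Gamma_1,\dots,\Gamma_n$ are the base curves that dominate $e'$, with multiplicities $k_i$, then $\sum k_i\deg(\Gamma_i/e')\le2m$.
For $e'=e$ one of the $k_i$ equals $m$, so none is larger.
Suppose that $e'\ne e$ and $k_i>m$. Then $\Gamma_i$ has degree $1$ over $e'$, and we may assume that it is given by $t=u=0$.
The elementary transformation along $\Gamma_i$ replaces $F(u,w)$ with $t^{-k_i}F(tu,w)$.
This lowers by $4m(k_i-m)$ the valuation of the resultant of two fixed coprime elements of $\Lambda$, so the process stops.
We have thus modified the standard lattice in $L^2$ along finitely many curves of $S$.
The result is a reflexive, hence locally free, sheaf of rank $2$ on $S$, and we take for $V$ the associated $\P^1$-bundle.

Let $H_V$ be the class of $\Lambda$ on $V$. Since $\delta=2m$, we have $K_V+\frac1mH_V\sim_\Q\pi^*D$ for some $\Q$-divisor $D$ on $S$.
On a $\P^1$-bundle we have $\pi_*(K_V^2)\equiv-4K_S$, so by squaring the relation $\frac1mH_V\sim_\Q\pi^*D-K_V$ we get
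\[
4D\equiv4K_S+\tfrac1{m^2}\pi_*(H_V^2).
\]
Let $p\colon Z'\to V$ and $q\colon Z'\to Z$ be a common resolution, and $H'=q^*H$.
The intersection cycle of two general members of $\Lambda$ on $V$ is the sum of a cycle of class $p_*(H'^2)$ and of an effective cycle supported on the base locus. The latter contains the transform of $e\times\{0\}$ with coefficient at least $m^2$. Hence
\[
4D\equiv(4K_S+e)+\tfrac1{m^2}(\pi p)_*(H'^2)+(\text{an effective $\Q$-divisor}).
\]
As $H'$ is nef and big, we can write it as the sum of an ample $\Q$-divisor $H_0$ and of an effective one.
For every nonzero nef real class $N$ on $S$ we get $H'^2\cdot(\pi p)^*N\ge H_0^2\cdot(\pi p)^*N>0$.
So $(\pi p)_*(H'^2)$ is big, and therefore $D$ is big.

By the choice of $S$, the centre on $V$ of a surface of $Z$ is a surface, or a curve not contained in a fibre.
Along such a curve the multiplicity of $\Lambda$ is at most $m$, and it does not increase under blowups, so $(V,\frac1m\Lambda)$ is canonical at the generic point of the curve.
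Hence $K_Z+\frac1mH$ is $\Q$-linearly equivalent to $q_*(\pi p)^*D$ plus an effective $\Q$-divisor.
As $D$ is big, the field in the statement contains two algebraically independent elements of $L$.

Finally, $K_{Z'}+\frac1mH'$ is the pullback of $K_Z+\frac1mH$ plus an effective divisor, and it has degree $0$ on a general fibre of $\pi p$.
So the ratios of sections are constant on these fibres, which means that they belong to $L$.
\end{proof}

\subsection{Regular maps do not cross walls}

\begin{proposition}
\label{p:invariance}
For every wall $W$ and every $f\in\Bir$, we have $\ell_W(\Lambda_f)\ne0$.
The sign $\epsilon_W(f)$ of this integer satisfies $\epsilon_W(gf)=\epsilon_W(f)$ for all $g\in G$.
\end{proposition}

\begin{proof}
We have $\Lambda_{gf}=\Lambda_f$ for $g\in\PGL_4(\C)$.
So by \eqref{e:transport} it suffices to show that for every wall $W$, the integers $\ell_W(\Lambda_\id)$ and $\ell_W(\Lambda_\sigma)$ are nonzero and have the same sign.
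Otherwise $\ell_W(\Lambda)=0$ for some $\Lambda=\Lambda_\id^i\Lambda_\sigma^j$, with $i,j\ge0$ not both zero.

Let $Z$ be the blowup of $\P^3$ at the four coordinate points and then along the six coordinate lines.
The map $\sigma$ lifts to an automorphism of $Z$, so $\Lambda$ is base point free on $Z$.
The variety $Z$ is toric, the symmetric group $\mathfrak S_4$ acts on it by permuting the homogeneous coordinates, and the class $K_Z+\frac1mH$ is invariant.
By averaging, we represent this class by a toric $\Q$-divisor that is $\mathfrak S_4$-invariant.
Its polytope is invariant under the standard representation of $\mathfrak S_4$ on $\mathbf R^3$, which is irreducible.
So the polytope is empty, or has dimension $0$ or $3$.
When it is not empty, its dimension is the Iitaka dimension of the divisor. This contradicts Proposition~\ref{p:adjoint}.
\end{proof}

We say that a wall $W$ \emph{separates} $f$ and $f'$ if $\epsilon_W(f)\ne\epsilon_W(f')$.
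In that case, by \eqref{e:transport}, the wall $h^*W$ separates $fh$ and $f'h$.

\begin{lemma}
\label{l:countable}
Given $f,f'\in\Bir$, only countably many pairs $(L,e)$ occur in the walls that separate $f$ and $f'$.
\end{lemma}

\begin{proof}
For such a wall, $\ell_W$ vanishes on $\Lambda_f^i\Lambda_{f'}^j$ for some positive integers $i,j$.
So it suffices to fix a linear system $\Lambda$ and to consider the walls with $\ell_W(\Lambda)=0$.
The field $L$ is the algebraic closure in $\K$ of the field given by Proposition~\ref{p:adjoint}, so it is determined by the integer $m$.

Now fix $L$, an identification $L=\C(\P^2)$, and a generator $\zeta_0$ of $\K$ over $L$.
The valuation $e$ corresponds to a curve of $\P^2$, as otherwise we would get $\lvert4K_{\P^2}\rvert\ne\emptyset$ by pushing forward.
It suffices to show that this curve is dominated by one of the finitely many base curves of $\Lambda$ on the model $\P^2\times\P^1$ given by $\zeta_0$.
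Suppose that it is not.
Up to the action of $\GL_2(\Ol_e)$ on both sides, the change of coordinate from $\zeta_0$ to $\zeta$ replaces the binary forms $F(u,w)$ with $F(t^ku,w)$ for some $k\ge0$.
If $k=0$ there is still no base curve over $e$. If $k>0$ the only one is $t=w=0$, with multiplicity $\delta$.
So $m\in\{0,\delta\}$, which contradicts $\delta=2m$.
\end{proof}

\begin{corollary}
\label{c:countable}
Let $\Sigma\subset\Bir$ be countable. The thick curves of the walls that separate $\id$ from some element of $\langle G,\Sigma\rangle$ belong to countably many isomorphism classes.
\end{corollary}

\begin{proof}
Suppose that $W$ separates $\id$ and $g_n\cdots g_1$, where $g_i\in G\cup\Sigma\cup\Sigma^{-1}$.
Then for some $i$ it separates $h=g_{i-1}\cdots g_1$ and $g_ih$, and $g_i\notin G$ by Proposition~\ref{p:invariance}.
So $(h^{-1})^*W$ separates $\id$ from an element of $\Sigma\cup\Sigma^{-1}$, and Lemma~\ref{l:countable} applies.
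\end{proof}

\section{Producing clusters from points}
\label{s:clusters}

\subsection{Prescribing jets}

The aim of this subsection is the following interpolation result.

\begin{proposition}
\label{p:jets}
Let $p_1,\dots,p_r\in Y$ be distinct points, and let $\phi_1,\dots,\phi_r\in\Bir$ be such that $p_i\in U_{\phi_i}$ and the points $\phi_i(p_i)$ are distinct.
Let $N\ge1$, and let $U,U'\subset Y$ be dense open sets.
There exists $b\in G$ such that:
\begin{enumerate}
\item at each $p_i$, the map $b$ is a local isomorphism with the same $N$-jet as $\phi_i$;
\item $b\colon P\to Q$ for some finite sets of points $P\subset U$ and $Q\subset U'$.
\end{enumerate}
\end{proposition}

Let $A=\PGL_2(\C)^3\subset\Aut(Y)$ and $T=A\times\PGL_4(\C)\times A$.
For $t=(h,\lambda,h')\in T$ we set $f_t=h\lambda h'$, and for $t=(t_1,\dots,t_n)\in T^n$ we set $f_t=f_{t_n}\cdots f_{t_1}$. All these maps belong to $G$.

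If $\lambda\in\PGL_4(\C)$ is general, the points $\lambda^{\pm1}(o_i)$ lie in $\A^3$, and \eqref{e:YP} gives
\[
\lambda\colon\{o,\lambda^{-1}(o_1),\lambda^{-1}(o_2),\lambda^{-1}(o_3)\}\to\{o,\lambda(o_1),\lambda(o_2),\lambda(o_3)\}.
\]
As $A$ is transitive on $Y$, we deduce by induction from \eqref{e:enlarge} that for a general $t\in T^n$ we have $f_t\colon P_t\to Q_t$, where
\[
P_t=\bigcup_i(f_{t_{i-1}}\cdots f_{t_1})^{-1}(P_{t_i}),\qquad Q_t=\bigcup_if_{t_n}\cdots f_{t_{i+1}}(Q_{t_i}).
\]
Each point of $P_t$ or $Q_t$ is given by a dominant rational map $T^n\rat Y$.

Let $J_r$ be the variety of $r$-tuples of $N$-jets of local isomorphisms $(\C^3,0)\to Y$, at $r$ distinct points of $Y$.
It is smooth and irreducible, and $f\in\Bir$ acts on the tuples whose support lies in $U_f$.

\begin{lemma}
\label{l:dominant}
For every $j\in J_r$ and every $n\ge\dim J_r$, the rational map $T^n\rat J_r$, $t\mapsto f_t(j)$, is dominant.
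\end{lemma}

\begin{proof}
The map $(t,j')\mapsto f_t(j')$ is a morphism on the open subset $\Omega\subset T\times J_r$ where $h'$ sends the support of $j'$ into $\A^3\cap\lambda^{-1}(\A^3)$.
Set $Z_0=\{j\}$, and let $Z_{n+1}$ be the closure of the image of $\Omega\cap(T\times Z_n)$.
Then $Z_n$ is irreducible, and it is the closure of the image of $T^n$.
For each $j'$ there exists $h'$ such that $(h'^{-1},\id,h',j')\in\Omega$, so $Z_n\subset Z_{n+1}$.
Hence $Z_n$ is a fixed variety $Z$ for all $n\ge\dim J_r$.
This variety is invariant under $A$, so its open subset $Z^\circ$ of tuples supported in $\A^3$ is not empty. Moreover $Z^\circ$ is invariant under the affine group.

Let $\mathfrak g$ be the Lie algebra of the polynomial vector fields on $\A^3$ whose lift to the space of jets is tangent to $Z^\circ$.
It is invariant under $\GL_3(\C)$, and contains $\partial_x$, $y\partial_x$ and $x^2\partial_x$.
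We check that it contains all polynomial vector fields, by a computation familiar from the work of Anders\'en and Lempert \cite{AL}.
From $[y^2\partial_y,y^k\partial_x]=ky^{k+1}\partial_x$ we get $y^k\partial_x\in\mathfrak g$ for all $k\ge0$.
Powers of linear forms span $\C[y,z]$, so $R\,\partial_x\in\mathfrak g$ for every $R\in\C[y,z]$.
Then $[R\,\partial_x,x^2\partial_x]=2xR\,\partial_x\in\mathfrak g$, and
\[
[x^k\partial_y,xR\,\partial_x]-[x^{k+1}\partial_y,R\,\partial_x]=x^kR\,\partial_y\in\mathfrak g.
\]
By symmetry $\mathfrak g$ contains every polynomial vector field.
These span the tangent space of $J_r$ at each point of $Z^\circ$, by the Chinese remainder theorem. So $Z=J_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:jets}]
Choose $j\in J_r$ with support $(p_1,\dots,p_r)$, and let $j'\in J_r$ be obtained by applying $\phi_i$ to the $i$-th component of $j$.
Set $M=\dim J_{r+1}$ and $n=2M$.

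We claim that for each point $q(t)$ of $Q_t$, the map
\[
T^n\rat J_r\times Y,\qquad t\mapsto(f_t(j),q(t))
\]
is dominant.
Write $q(t)=f_{t_n}\cdots f_{t_{i+1}}(q')$, with $q'\in Q_{t_i}$.
If $i\le M$, fix general $t_1,\dots,t_i$. The point $q'$ is not in the support of $f_{t_i}\cdots f_{t_1}(j)$, so by adding a jet at $q'$ we get an element of $J_{r+1}$. We apply Lemma~\ref{l:dominant} to this element and to the last $n-i\ge M$ factors.
If $i>M$, observe that $q(t)$ only depends on $t_i,\dots,t_n$. For general fixed values of these, $f_t(j)$ is a dominant function of $t_1,\dots,t_{i-1}$, again by Lemma~\ref{l:dominant}.
This proves the claim, which also holds for $j'$.

By generic smoothness, there is a dense open set $T'\subset T^n$ on which all the maps in the claim, for $j$ and for $j'$, are smooth morphisms.
The set
\[
R=\{(t,s)\in T'\times T'\mid f_t(j)=f_s(j')\}
\]
is not empty. By base change, the maps $R\to T'\times Y$ given by $(s,q(t))$ and by $(t,q(s))$ are smooth, hence open.
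So a general pair $(t,s)\in R$ satisfies
\[
P_t\subset U,\qquad P_s\subset U',\qquad Q_s\subset f_t(U\cap U_{f_t}),\qquad Q_t\subset f_s(U'\cap U_{f_s}).
\]
The map $b=f_s^{-1}f_t$ sends $j$ to $j'$, and by \eqref{e:enlarge} we have
\[
b\colon P_t\cup f_t^{-1}(Q_s)\to P_s\cup f_s^{-1}(Q_t).\qedhere
\]
\end{proof}

\subsection{Attainable constellations}

\begin{definition}
A constellation $\alpha$ on $Y$ is \emph{attainable} if there exist $f\in G$, a finite set of points $P$, and a constellation $\gamma$ whose support is disjoint from that of $\alpha$, such that $f\colon P\to\alpha\cup\gamma$.
\end{definition}

For instance a point is attainable, and so is each cluster of an attainable constellation.

\begin{lemma}
\label{l:attainable}
\begin{enumerate}
\item \label{l:attainable:1}
If each cluster of $\alpha$ is isomorphic to an attainable cluster, then $\alpha$ is attainable. Moreover, we can take $\gamma$ with support in any given dense open set.
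\item \label{l:attainable:2}
Let $u\in\Bir$ be such that $u\colon\alpha\to\beta$, with $\alpha$ attainable.
There exists $f\in G$ such that $uf\colon P\to\beta\cup\gamma$, where $\beta$ and $\gamma$ have disjoint supports.
In particular, if $u\in G$ then $\beta$ is attainable.
\item \label{l:attainable:3}
Let $\alpha$ be a constellation on $\Bl_PY$ whose clusters are isomorphic to attainable clusters. Then $P\cup\alpha$ is an attainable constellation on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{l:attainable:1}
If $f_1\colon P_1\to\beta_1$ and $f_2\colon P_2\to\beta_2$, then for a general $h\in A$ the rule \eqref{e:enlarge} gives
\[
f_2hf_1\colon P_1\cup(hf_1)^{-1}(P_2)\to f_2h(\beta_1)\cup\beta_2.
\]
Here $f_2h$ is a local isomorphism on the support of $\beta_1$, and sends it away from the support of $\beta_2$.
By induction we find $f\in G$ with $f\colon P\to\beta$, where $\beta$ has among its clusters an isomorphic copy of each cluster of $\alpha$, at distinct points.

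By Proposition~\ref{p:jets} and Lemma~\ref{l:determinacy}, there exists $b\in G$ that sends these copies onto the clusters of $\alpha$, and sends the other clusters of $\beta$ to clusters in the given open set, away from the support of $\alpha$.
We can also ask that $b\colon P_b\to Q_b$, where $P_b\subset U_{f^{-1}}$ and where $Q_b$ lies in the given open set, away from the support of $\alpha$.
Then $bf\colon P\cup f^{-1}(P_b)\to b(\beta)\cup Q_b$ is as required.

\ref{l:attainable:2}
By \ref{l:attainable:1} we have $f\colon P\to\alpha\cup\gamma'$, where the support of $\gamma'$ lies in $U_u$ and is sent by $u$ away from the support of $\beta$. We take $\gamma=u(\gamma')$.

\ref{l:attainable:3}
By \ref{l:attainable:1} we may assume that $P$ is the origin $0\in\A^3$, and that $\alpha$ is supported on the exceptional plane.
The map $\tau_x=(x,xy,xz)$ identifies $\A^3$ with a chart of the blowup.
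After a linear change of coordinates the support of $\alpha$ lies in this chart, so $\alpha=\tau_x(\alpha')$ for a constellation $\alpha'$ on $\A^3$ whose clusters are isomorphic to those of $\alpha$.
By Lemma~\ref{l:regular_maps},
\[
\tau_x\colon\{(0,\infty,\infty),(\infty,0,0)\}\cup\alpha'\to\{0,o\}\cup\alpha.
\]
The left-hand side is attainable by \ref{l:attainable:1}, hence so is the right-hand side by \ref{l:attainable:2}. Its cluster at the origin is $\{0\}\cup\alpha$.
\end{proof}

\subsection{Weighted blowups}

\begin{proposition}
\label{p:weighted}
For each odd integer $N\ge1$, there exists an attainable cluster $\gamma_N$ at the origin of $\A^3$ that contains the monomial divisor $(1,1,N)$, and whose other elements $v$ satisfy $v(x)=1$ and $v(z)<N$.
\end{proposition}

\begin{proof}
We take for $\gamma_1$ the origin itself. Assume that $\gamma_N$ is constructed.
After applying $(x,y+cx,z)$ for a general $c\in\C$, which preserves the stated properties, we may assume that $v(y)=1$ for all $v\in\gamma_N$.

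The cluster of monomial divisors $\kappa=\{(1,1,1),(1,2,2)\}$ consists of the origin and of a point on its exceptional plane, so it is attainable by Lemma~\ref{l:attainable}\ref{l:attainable:3}.
The clusters
\[
\kappa^+=\{(1,1,-1),(1,2,-2)\},\qquad\kappa^-=\{(-1,-1,1),(-1,-2,2)\}
\]
are isomorphic to $\kappa$, and are centred at the points $(0,0,\infty)$ and $(\infty,\infty,0)$.
So $\gamma_N\cup\kappa^+\cup\kappa^-$ is attainable.

The map $\theta=(x,x^2/y,x^2z)$ belongs to $G$ by Lemma~\ref{l:regular_maps}, and is an isomorphism over $x\in\C^*$.
It acts on monomial divisors by
\[
\pm(1,2,-2)\mapsto\pm(1,0,0)\mapsto\pm(1,2,2),\qquad\pm(1,1,-1)\mapsto\pm(1,1,1).
\]
For $v\in\gamma_N$, the divisor $\theta(v)$ has values $1,1,v(z)+2$ on $x,y,z$, so it is centred at the origin. Hence
\[
\theta\colon\gamma_N\cup\kappa^+\cup\kappa^-\to\theta(\gamma_N)\cup\kappa\cup\{(-1,-1,-1),(-1,-2,-2)\},
\]
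and the last two divisors are centred at $o$.
By Lemma~\ref{l:attainable}\ref{l:attainable:2} we can take $\gamma_{N+2}=\theta(\gamma_N)\cup\kappa$.
\end{proof}

\section{Crossing a wall}
\label{s:crossing}

In this section we fix a nodal rational plane curve $e$ of degree $13$, as in Example~\ref{e:thick}. We choose general affine coordinates $x,y$ on its plane, and set $L=\C(x,y)$.
Let $F\in\C(x)[y]$ be the equation of $e$ that is monic in $y$.
Our goal is the following:

\begin{proposition}
\label{p:crossing}
There exist $u\in\Bir$ and constellations $\alpha,\beta$ on $Y$ such that $\alpha$ is attainable, $u\colon\alpha\to\beta$, and $u$ is separated from $\id$ by a wall whose thick curve is isomorphic to $(L,e)$.
\end{proposition}

\subsection{A divisor over the thick curve}

We first turn the blowup of a point into a divisor over $e$.
This relies on a known phenomenon: a point on a line flopped by a regular map is sent to a divisor over a curve. See \cite[Example~4.1 and Remark~4.2]{BH}, where the construction is attributed to Gizatullin.

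\begin{lemma}
\label{l:ribbon}
There exist $w\in G$, finite sets of points $P_1,Q_1\subset Y$, a closed subset $B\subset Y$ of dimension at most $1$, and $r\in\C(x)[y]$, such that:
\begin{enumerate}
\item \label{l:ribbon:1}
$w(\Div(Y)\cup P_1)=\Div(Y)\cup Q_1\cup\{\rho\}$, where $\rho=e[(z-r)/F^2]$;
\item \label{l:ribbon:2}
$w^{-1}$ induces an open immersion $Y\setminus B\to\Bl_{P_1}Y$;
\item \label{l:ribbon:3}
the surface $\{z=\infty\}$ meets $B$ in a finite set and does not meet $Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\chi=x/(x-1)$ and $\omega=(x,\chi y,z/\chi)$.
This map is conjugate to $\tau_\chi$ by $(x,y,1/z)$. So by Lemma~\ref{l:regular_maps} it belongs to $G$, it is an isomorphism over $x\notin\{0,1\}$, and
\[
\omega\colon\{(0,\infty,0),(1,0,\infty)\}\to\{(0,0,\infty),(1,\infty,0)\}.
\]
The functions $x,\chi y,z/\chi$ have orders $1,2,0$ at the origin, and the residues of $\chi y/x^2$ and $z/\chi$ are $-y/x$ and $-z/x$.
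So $\omega$ sends the origin to the monomial divisor $(1,2,0)$.

Let $z\mapsto(\xi(z),\eta(z))$ be a general birational parametrisation of $e$.
The functions $\xi$ and $\eta$ have the same $13$ poles, all simple and in $\C^*$.
Choose $\psi\in\C(z)$ with the same simple poles and with $13$ simple zeros in $\C^*$. After multiplying $\psi$ by a constant, $-\xi/\psi$ takes neither of the values $0,1$ at these poles.
The map
\[
\tau=(\xi+\psi x,\ \eta+\psi y,\ z)
\]
belongs to $G$ by Lemma~\ref{l:regular_maps}, and is an isomorphism over the values of $z$ that are not zeros or poles of $\psi$.
Near a pole, $\tau$ is the translation by $(\xi/\psi,\eta/\psi)$, which is an isomorphism there, followed by $(\psi x,\psi y,z)$.
Near a zero, it is $(\psi x,\psi y,z)$ followed by the translation by $(\xi,\eta)$.
So Lemma~\ref{l:regular_maps}\ref{l:regular_maps:2} gives $\tau\colon P_\tau\to Q_\tau$, where the first coordinate of each point of $P_\tau$ is either $\infty$ or the value of $-\xi/\psi$ at a pole.

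In particular $P_\tau\subset U_{\omega^{-1}}$, and the points $(0,0,\infty)$ and $(1,\infty,0)$ lie in $U_\tau$.
By \eqref{e:enlarge}, the map $w=\tau\omega$ satisfies $w\colon P\to Q_1$ for some finite sets of points, with $0\notin P$.
Setting $P_1=P\cup\{0\}$, we get the equality in \ref{l:ribbon:1}, where $\rho$ is the monomial divisor with weights $(1,2,0)$ in the coordinates $x-\xi(z)$, $y-\eta(z)$, $z$.

The map $w^{-1}\colon Y\rat\Bl_{P_1}Y$ contracts no surface, which gives \ref{l:ribbon:2}.
We obtain \ref{l:ribbon:3} by composing $w$ with a general M\"obius map in the variable $z$. In the description of $\rho$, this only changes the parametrisation $(\xi,\eta)$.

It remains to find $r$.
The parametrisation identifies the residue field of $\Ol_e=\C(x)[y]_{(F)}$ with $\C(z)$.
Since $\eta'\ne0$, by Hensel's lemma the element $z$ of this field has a lift $r$ to $\Ol_e/(F^2)=\C(x)[y]/(F^2)$ such that $\eta(r)\equiv y\pmod{F^2}$.
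The centre of $\rho$ on $Y$ is the curve $x=\xi(z)$, $y=\eta(z)$, whose local ring is $\Ol_e[z]_{(F,z-r)}$.
This ring has the two regular systems of parameters $(x-\xi(z),y-\eta(z))$ and $(F,z-r)$, and modulo the square of its maximal ideal we have
\[
y-\eta(z)\equiv-\eta'(r)(z-r).
\]
So the two systems define the same monomial valuation with weights $(1,2)$. For the first system this valuation is $\rho$, and for the second one it is $e[(z-r)/F^2]$.
\end{proof}

\subsection{A Jonqui\`eres map}

We now perform the elementary transformations that extract $\rho$, and at the same time we contract the fibres where $r$ has a pole.
Straightening a surface $z=r(x,y)$ through a given curve is a standard tool for Cremona equivalence, see for instance \cite{MP}. What we need here is control of the divisors that it extracts.

The conclusions of Lemma~\ref{l:ribbon} are preserved if we compose $w$ with a M\"obius map in $x$ or a translation in $y$, and transport the other data accordingly.
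So we may assume that the coefficients of $F$ and $r$ are regular at $x=\infty$. Let $\Delta_1\subset\C$ be the set of their poles.
After a general translation in $y$, we may also assume that:
\begin{itemize}
\item no point of $Q_1$ lies on $\{y=0\}$;
\item for each $c\in\Delta_1$ we have $(c,0,\infty)\notin B$, and $F$ is a power of $x-c$ times a unit at the point $(c,0)$.
\end{itemize}
Choose a set $\Delta_0\subset\C\setminus\Delta_1$ of $\lvert\Delta_1\rvert+1$ general values. For $c\in\Delta_0$, we then have $(c,\infty,\infty)\notin B$, and no point of $Q_1$ lies on $\{x=c\}$.
We set
\[
\Delta=\Delta_0\cup\Delta_1,\qquad R_i=\prod_{c\in\Delta_i}(x-c),\qquad\phi=R_0/R_1.
\]
To each $c\in\Delta$ we attach a point $s_c\in\P^1\times\P^1$ and two functions $y_c,\mu_c$:
\[
\begin{array}{llll}
s_c=(c,0),& y_c=y,& \mu_c=x-c&\text{if }c\in\Delta_1,\\[2pt]
s_c=(c,\infty),& y_c=1/y,&\mu_c=1/y&\text{if }c\in\Delta_0.
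\end{array}
\]
In both cases $x-c$ and $y_c$ are local coordinates at $s_c$, the function $F$ is a power of $\mu_c$ times a unit, and $\phi$ is $(x-c)^{\pm1}$ times a unit.
In particular the integer $k_c=\ord_{s_c}(F^2/\phi)$ is odd.

We replace $r$ with $r+F^2\bigl((y-1)/R_1\bigr)^k$, for a large integer $k$.
This does not change $\rho$, and the coefficients of $r$ are still regular on $\P^1\setminus\Delta_1$.
Now at each $s_c$ the function $r$ is $\mu_c^{-n_c}$ times a unit, where $n_c>\lvert k_c\rvert$.
We set
\[
y'=\phi y,\qquad z'=\phi\,\frac{z-r}{F^2},\qquad z_c=\frac1z-\frac1r,\qquad N_c=k_c+2n_c.
\]
The functions $x-c,y_c,z_c$ generate $\K$, and are local coordinates on $Y$ at the point $p_c=(s_c,\infty)\notin B$.
The integer $N_c$ is odd and positive.
Let $\alpha_c$ be the cluster at $p_c$ that in these coordinates is the cluster $\gamma_{N_c}$ of Proposition~\ref{p:weighted}, and let $\nu_c\in\alpha_c$ be its monomial element with weights $(1,1,N_c)$.
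Finally, let $M\simeq\P^3$ be the model of $\K$ with affine coordinates $x,y',z'$, and set
\[
\Dl=\Div(Y)\cup Q_1\cup\{\rho\}\cup\bigcup_{c\in\Delta}\alpha_c.
\]

\begin{lemma}
\label{l:jonquieres}
\begin{enumerate}
\item \label{l:jonquieres:1}
We have $\Div(M)\subset\Dl$, and the plane at infinity of $M$ is the surface $\{x=\infty\}$ of $Y$.
\item \label{l:jonquieres:2}
Every $v\in\Dl\setminus\Div(M)$ is negative on one of $x,y',z'$, or is centred at a point of the affine part of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a computation.
Let $c\in\Delta$, and let $v$ be a divisor such that
\begin{equation}
\label{e:conditions}
v(x-c)=1,\qquad v(y_c)>0,\qquad v(y')\ge0,\qquad v(z')\ge0.
\end{equation}
Then $v(\mu_c)=1$. This is clear if $c\in\Delta_1$, and follows from $v(y')=1-v(y_c)$ if $c\in\Delta_0$.
So $v(r)=-n_c$ and $v(z-r)=k_c+v(z')>v(r)$. Hence $z/r$ has residue $1$, and
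\begin{equation}
\label{e:zc}
z_c=-z'\cdot\frac{F^2}{\phi\, r^2}\cdot\frac rz\qquad\text{satisfies}\qquad v(z_c)=N_c+v(z').
\end{equation}

\ref{l:jonquieres:1}
The rings $\C(x)[y,z]$ and $\C(x)[y',z']$ coincide after inverting $F$.
So the surfaces of the affine part of $M$ that dominate the $x$-line are, on the one hand, the surface $\{F=0\}$ of $M$, which is $e[z']=\rho$, and on the other hand the surfaces of $Y$ that dominate the $x$-line and differ from $\{y=\infty\}$, $\{z=\infty\}$ and $\{F=0\}$.

Let $c\in\C\setminus\Delta$. Then $\phi$ is a unit at $c$, the coefficients of $F$ and $r$ are regular at $c$, and $F$ is monic. So the plane $\{x=c\}$ of $M$ is the surface $\{x=c\}$ of $Y$.
As $\phi/x$ is a unit at $x=\infty$, the same argument in the chart $(1/x,y'/x,z'/x)$ identifies the plane at infinity of $M$ with the surface $\{x=\infty\}$ of $Y$.

Now let $c\in\Delta$, and let $v$ be the plane $\{x=c\}$ of $M$.
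The function $y_c/(x-c)$ is $(y')^{\pm1}$ times a function of $x$ that is a unit at $c$.
So $v$ restricts to $\ord_{s_c}$ on $L$, and satisfies \eqref{e:conditions}.
By \eqref{e:zc} we have $v(z_c)=N_c$, and the residue of $z_c/(x-c)^{N_c}$ is the product of $z'$ by a nonzero element of $\C(y')$.
It is thus algebraically independent from the residue of $y_c/(x-c)$, which proves that $v=\nu_c$.

\ref{l:jonquieres:2}
Let $v\in\Dl\setminus\Div(M)$ be nonnegative on $x,y',z'$.

If $v\in\alpha_c$, then $v\ne\nu_c$, so $v(x-c)=1$ and $v(z_c)<N_c$ by Proposition~\ref{p:weighted}.
Then $v$ satisfies \eqref{e:conditions}, and we get a contradiction with \eqref{e:zc}.

Assume that $v\in\Div(Y)$.
The function $y'$ has a pole along $\{y=\infty\}$ and along $\{x=c\}$ for $c\in\Delta_1$, and $z'$ has a pole along $\{z=\infty\}$ and $\{F=0\}$.
By the proof of \ref{l:jonquieres:1}, the only remaining possibility is $v=\{x=c\}$ with $c\in\Delta_0$.
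Then $v$ has value $1$ on each of $x-c,y',z'$, so its centre on $M$ is a point.

Finally, assume that $v$ is a point $q\in Q_1$.
We have $x(q)\ne\infty$ since $v(x)\ge0$, and $x(q)\notin\Delta_0$.
We also have $x(q)\notin\Delta_1$, since $y(q)\ne0$ and $v(y')\ge0$.
So $\phi$ is a unit at $q$, and $y(q)\ne\infty$. Moreover $z(q)\ne\infty$ by Lemma~\ref{l:ribbon}\ref{l:ribbon:3}.
Hence $F$ and $z-r$ are regular at $q$, and $\ord_q(z-r)\le1$.
As $v(z')\ge0$, this forces $F(q)\ne0$.
So $Y\rat M$ is a local isomorphism at $q$, and the centre of $v$ on $M$ is a point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:crossing}]
Let $w'=(x,y',z')\in\Bir$, so that $w'(\Div(M))=\Div(\P^3)$.
Let $\lambda\in\GL_3(\C)$ be general, and set $u=\lambda w'w$.

The points $\lambda^{-1}(o_i)$ are general points of the plane at infinity.
By Lemma~\ref{l:jonquieres}\ref{l:jonquieres:1}, as divisors they are the images by $w'$ of three general points $q_1,q_2,q_3$ of the surface $\{x=\infty\}\subset Y$. In particular the $q_i$ are not in $B$, and differ from the $p_c$.
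By Lemma~\ref{l:ribbon}\ref{l:ribbon:2} and Lemma~\ref{l:attainable}\ref{l:attainable:3}, the set
\[
\alpha=P_1\cup w^{-1}\Bigl(\{q_1,q_2,q_3\}\cup\bigcup_{c\in\Delta}\alpha_c\Bigr)
\]
is an attainable constellation on $Y$.
Using Lemma~\ref{l:ribbon}\ref{l:ribbon:1} and \eqref{e:YP} we get
\begin{align*}
u(\Div(Y)\cup\alpha)&=\lambda w'(\Dl\cup\{q_1,q_2,q_3\})\\
&=\Div(Y)\cup\{o\}\cup\lambda w'(\Dl\setminus\Div(M)).
\end{align*}
The set $\Dl\setminus\Div(M)$ is finite.
A divisor that is negative on one of $x,y',z'$ is negative on their general linear combinations, so its image by $\lambda w'$ is centred at $o$.
By Lemma~\ref{l:jonquieres}\ref{l:jonquieres:2}, the set $\beta=\{o\}\cup\lambda w'(\Dl\setminus\Div(M))$ is therefore a constellation on $Y$, and $u\colon\alpha\to\beta$.

Consider the wall $W=(L,e,\zeta)$, where $\zeta=z-r$. The normalised linear systems
\[
\Lambda_\id=\langle1,x,y,\zeta+r\rangle,\qquad\Lambda_{w'}=\langle F^2,F^2x,F^2\phi y,\phi\zeta\rangle
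\]
both have $\delta=1$, and they have $m=0$ and $m=1$ respectively.
So $W$ separates $\id$ and $w'$, and $w^*W$ separates $w$ and $w'w$.
Since $w,\lambda\in G$, Proposition~\ref{p:invariance} shows that $w^*W$ separates $\id$ and $u$.
\end{proof}

\section{Proof of the main theorems}
\label{s:proof}

Theorem~\ref{t:main} is the case $\Sigma=\emptyset$ of Theorem~\ref{t:main_bis}.

\begin{proof}[Proof of Theorem~\ref{t:main_bis}]
By Example~\ref{e:thick} and Corollary~\ref{c:countable}, we can choose a nodal rational plane curve $e$ of degree $13$ with the following property:
\begin{equation}
\label{e:choice}
\parbox{0.8\textwidth}{no wall whose thick curve is isomorphic to $(\C(\P^2),e)$ separates $\id$ from an element of $\langle G,\Sigma\rangle$.}
\end{equation}
Let $u$ be given by Proposition~\ref{p:crossing}.
By Lemma~\ref{l:attainable}\ref{l:attainable:2}, there exists $f\in G$ such that $a=uf$ satisfies
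\[
a\colon P\to\beta,
\]
for a finite set of points $P$ and a constellation $\beta$.
By \eqref{e:transport} and Proposition~\ref{p:invariance}, there is a wall $W=(L_0,e_0,\zeta_0)$ that separates $\id$ and $a^{-1}$, and whose thick curve is isomorphic to $(\C(\P^2),e)$.

By Lemma~\ref{l:countable}, the fields of the walls that separate $\id$ and $a^{-1}$ form a countable family $L_0,L_1,\dots$.
At a general point of $Y$, each $L_i$ defines a tangent direction, that of the fibres of the corresponding fibration.
As $\C$ is uncountable, there is a point $p$ outside the support of $\beta$ where all these directions are defined, and there is a tangent direction at $p$ that is different from all of them.

We apply Proposition~\ref{p:jets} to the point $p$ and to the support of $\beta$, with $U=U'=U_{a^{-1}}$.
Using Lemma~\ref{l:determinacy}, we obtain $b\in G$ such that:
\begin{itemize}
\item $b$ is a local isomorphism on the support of $\beta$, and fixes each element of $\beta$;
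\item $b$ is a local isomorphism at $p$, fixes $p$, and sends the chosen direction to the direction of $L_0$;
\item $b\colon P_b\to Q_b$, with $P_b,Q_b\subset U_{a^{-1}}$.
\end{itemize}
By \eqref{e:enlarge} we have
\[
P\cup a^{-1}(P_b)\xrightarrow{\ a\ }\beta\cup P_b\xrightarrow{\ b\ }\beta\cup Q_b\xrightarrow{\ a^{-1}\ }P\cup a^{-1}(Q_b).
\]
So $g_0=a^{-1}ba$ induces a pseudo-isomorphism between two blowups of $Y$ at finitely many distinct points.

The second property of $b$ implies that $b^*L_0$ is none of the $L_i$. Hence the wall $W'=b^*W$ does not separate $\id$ and $a^{-1}$.
Using Proposition~\ref{p:invariance} and \eqref{e:transport}, we get
\[
\epsilon_{W'}(a^{-1})=\epsilon_{W'}(\id)=\epsilon_{W'}(b)=\epsilon_W(\id)\ne\epsilon_W(a^{-1})=\epsilon_{W'}(a^{-1}b).
\]
So $a^*W'$ separates $\id$ and $g_0$, and \eqref{e:choice} gives $g_0\notin\langle G,\Sigma\rangle$.

By Lemma~\ref{l:Y_to_P3}, there exist $h,h'\in\Aut(Y)$ such that $g=h'g_0h^{-1}$ induces a pseudo-isomorphism between two blowups of $\P^3$ at finitely many distinct points.
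Since $\Aut(Y)\subset G$, the map $g$ does not belong to $\langle G,\Sigma\rangle$ either.
\end{proof}

\end{document}
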